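\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bfm}{\mathbf m}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
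\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\title{Counting CM Points of Bounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count principally polarized abelian varieties of dimension $g$ with complex multiplication whose field of moduli has degree at most $d$. For every $g\ge 3$ their number is asymptotic to $c_g\,d^{\,g(g+1)/2+2}$, and almost all of them are isogenous to a power of an elliptic curve. For $g=2$ the number is $d^{5+o(1)}$. The results are unconditional, and all CM types and endomorphism rings are allowed.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cA_g$ be the coarse moduli space over $\Q$ of principally polarized abelian varieties of dimension $g$, and let
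\[
n=\dim\cA_g=g(g+1)/2 .
\]
A point $x\in\cA_g(\overline\Q)$ is a \emph{CM point} if its abelian variety has complex multiplication. Its \emph{degree} is $\deg x=[\Q(x):\Q]$. Define
\[
N_g(d)=\#\{x\in\cA_g(\overline\Q): x\text{ is a CM point},\ \deg x\le d\}.
\]

When $g=1$, the degree of a CM point is the class number of an imaginary quadratic order. Thus the finiteness of $N_1(d)$ is Gauss's class number conjecture, proved by Heilbronn. For general $g$, finiteness follows from Tsimerman's lower bound for Galois orbits \cite{Ts18}; see Orr and Skorobogatov \cite{OS}. This leaves the quantitative form of the class number problem in dimension $g$.

\begin{problem}
Determine the growth of $N_g(d)$ as $d\to\infty$.
\end{problem}

We give an asymptotic formula for every $g\ge3$. For $g=2$ we determine the exponent of growth, but we do not obtain an asymptotic formula.

\subsection{Main Results}

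\begin{theorem}\label{thm:main}
Let $g\ge2$.
\begin{enumerate}[(i)]
\item If $g\ge3$, then
\[
N_g(d)\sim c_g\,d^{\,n+2}
\]
as $d\to\infty$, where $c_g>0$ is given by the Euler product \eqref{eq:constant}.
\item If $g=2$, then $d^5\ll N_2(d)\ll_\epsilon d^{5+\epsilon}$.
\end{enumerate}
\end{theorem}

The proof also describes a typical CM point.

\begin{corollary}\label{cor:typical}
Let $g\ge3$. When CM points $x=(A,\lambda)$ of $\cA_g$ are ordered by degree, $100\%$ of them have the following properties: $A$ is isogenous to a power of an elliptic curve, $\Aut(A,\lambda)=\{\pm1\}$, and $\Q(x)$ is the ring class field of the center of $\End A$.
\end{corollary}

Say that a CM point is \emph{of elliptic type} if its abelian variety is isogenous to $E^g$ for an elliptic curve $E$. Write $N_g(d)=N_g^{\rm ell}(d)+N_g^{\rm rest}(d)$, where the first term counts the points of elliptic type. Theorem \ref{thm:main} and Corollary \ref{cor:typical} follow at once from the next two results.

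\begin{theorem}\label{thm:rest}
If $g\ge3$, then $N_g^{\rm rest}(d)\ll_\epsilon d^{\,n+3/2+\epsilon}$. Moreover, $N_2^{\rm rest}(d)\ll_\epsilon d^{5+\epsilon}$.
\end{theorem}

\begin{theorem}\label{thm:ell}
If $g\ge3$, then $N_g^{\rm ell}(d)\sim c_g\,d^{\,n+2}$, and all but $o(d^{\,n+2})$ of these points have the properties in Corollary \ref{cor:typical}. Moreover, $N_2^{\rm ell}(d)\asymp d^5$.
\end{theorem}

\subsection{Method of Proof}

There are roughly $|D|^{n/2}$ points of elliptic type attached to a quadratic order of discriminant $D$, and their degrees are roughly $|D|^{1/2}$. Summing over $|D|\le d^2$ gives the exponent $n+2$. The main work is to bound all other points, without any strong bound for torsion in class groups or for the number of number fields. There are three steps.

First, we bound degrees from below. As in \cite{Ts18}, we combine the averaged Colmez formula with transcendence theory. We apply the period theorem of Gaudron and R\'emond \cite{GR} to an auxiliary abelian variety, whose period lattice is a quotient of the order generated by the \emph{skew} central endomorphisms of $A$. That order can be much smaller than the center of $\End A$, and we need the resulting gain.

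Second, we bound the number of points with a given CM algebra by a product of $p$-adic integrals. When the algebra is split at $p$, the integral is controlled by Harish-Chandra's descent to a Levi subgroup. Resolution of singularities then gives a bound that is uniform over all primes and all ramified forms.

Third, we sum over CM algebras by fibering over their totally real subalgebras. Here we use the technique of Kl\"uners \cite{Kl} and of Alberts, Lemke Oliver, Wang, and Wood \cite{ALOWW}, in which a uniform bound for the fibers, involving class group torsion, is summed against a weak count of the base fields. A local inequality shows that Schmidt's bound \cite{Sch}, together with the known counts in degree at most $5$, is enough.

For the points of elliptic type we need the exact degree of a typical point. We obtain it from the theorem of Gelander and Levit \cite{GL} on lattices in $p$-adic groups of higher rank.

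\subsection{History of the Problem}

For $g=1$, Soundararajan \cite{Sou} proved that the number of imaginary quadratic fields of class number at most $d$ is asymptotic to $3\zeta(2)\zeta(3)^{-1}d^2$. Hence the number of CM points of degree at most $d$ with maximal endomorphism ring is asymptotic to a constant times $d^3$. His proof rests on the distribution of $L(1,\chi_D)$ \cite{GS}, as does the last step of ours.

For $g\ge2$, Edixhoven asked whether $\deg x$ is at least a fixed power of the discriminant of the center of $\End A$, and proved this for $g=2$. Further cases, and the general case under the Generalized Riemann Hypothesis, were proved by Tsimerman \cite{Ts12} and by Ullmo and Yafaev \cite{UY}. Tsimerman \cite{Ts18} then proved the bound for all $g$, using the averaged Colmez formula \cite{AGHM,YZ}. Together with the height bound for period matrices of Pila and Tsimerman \cite{PT}, this gives $N_g(d)\ll d^{C(g)}$ with an unspecified exponent. There are also classifications of points of very small degree on $\cA_2$, such as \cite{GHR,KS}. To our knowledge, the exponent of growth of $N_g(d)$ had not been determined for any $g\ge2$.

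\subsection{Layout of the Paper}

Section \ref{sec:degree} proves the lower bounds for degrees. Section \ref{sec:mass} sets up the mass formula and bounds its local factors. Section \ref{sec:local} compares these two estimates one prime at a time. We prove Theorem \ref{thm:rest} in Section \ref{sec:rest} and Theorem \ref{thm:ell} in Section \ref{sec:ell}.

\subsection{Notation}\label{ss:notation}

We regard $\overline\Q$ as a subfield of $\C$. Implied constants may depend on $g$, on $\epsilon$, and on the parameter $w$ of Section \ref{sec:local}. For a product $Z$ of number fields, $\cO_Z$, $D_Z$, and $\Cl_Z$ denote its maximal order, absolute discriminant, and class group. The valuation $v$ on $\overline\Q_p$ has $v(p)=1$. For a set or a tuple of elements, $v$ denotes the least of their valuations.

Let $x=(A,\lambda)$ be a CM point, let $\Lambda=H_1(A,\Z)$, and let $V=\Lambda\otimes\Q$. The center $Z$ of $\End(A)\otimes\Q$ is a product of CM fields, one for each isogeny class of simple factors of $A$. The \emph{multiplicity} of such a field is the multiplicity of the simple factor in $A$. We have $\End(A)\otimes\Q=\End_Z(V)$, the complex structure of $V\otimes\R$ lies in $Z\otimes\R$, and the Rosati involution acts on $Z$ as complex conjugation $z\mapsto\bar z$.

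Let $F\subset Z$ be the fixed algebra of conjugation, and let $e=\dim_\Q F$. Each of the $e$ homomorphisms $F\to\overline\Q$ has a multiplicity. These form a partition
\[
\bfm=(m_1\ge\dots\ge m_e)
\]
of $g$, which we call the \emph{shape} of $x$, or of $Z$. We put $m=m_1$. The point $x$ is of elliptic type exactly when $e=1$.

\section{Lower Bounds for the Degree}\label{sec:degree}

In this section we bound $\deg x$ from below in terms of certain discriminants. Put
\[
\fr=\{z\in Z:\bar z=-z,\ z\Lambda\subset\Lambda\},\qquad P=\Z+\fr^2,\qquad R=P\oplus\fr .
\]
Here $\fr^2$ is the group generated by products of two elements of $\fr$. Since $\fr^3\subset\fr$, the lattice $P$ is an order of $F$, and $R$ is an order of $Z$.

For $1\le t\le m$, let $Z_t$ be the product of the factors of $Z$ of multiplicity at least $t$. It has dimension $2e_t$, where $e_t=\#\{i:m_i\ge t\}$. Let $\fr_t$, $P_t$, $R_t$ be the images of $\fr$, $P$, $R$ in $Z_t$, and let $\Delta_t$ be the absolute discriminant of $R_t$. Let $Q$ be the product of the odd primes that divide $D_Z$ exactly once.

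\begin{proposition}\label{prop:degree}
For every CM point $x$,
\begin{enumerate}[(i)]
\item $\Delta_t\ll(\deg x)^{2e_t+\epsilon}$ for $1\le t\le m$, and
\item $Q\ll(\deg x)^{2+\epsilon}$.
\end{enumerate}
\end{proposition}

We use two deep results. The first is the period theorem \cite[Th\'eor\`eme 1.3 in the arXiv version]{GR}. Let $B$ be an abelian variety of dimension $b$ over a number field $k\subset\C$, with a polarization $\mathcal L$. If a period $\varpi$ of $B$ lies in the tangent space of no proper abelian subvariety, then
\begin{equation}\label{eq:period}
(\deg_{\mathcal L}B)^{1/b}\ll_b[k:\Q]\,\|\varpi\|_{\mathcal L}^2\,
\max\bigl\{1,\ h_{\rm Fal}(B),\ \log([k:\Q]\|\varpi\|_{\mathcal L}^2)\bigr\}.
\end{equation}
Here $h_{\rm Fal}$ is the stable Faltings height. The second result is a consequence of the averaged Colmez formula \cite[\S3]{Ts18}. If $B$ has complex multiplication by the maximal order of a CM field $K$ of degree at most $2g$, then
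\begin{equation}\label{eq:colmez}
h_{\rm Fal}(B)\ll D_K^{\epsilon}.
\end{equation}

Choose a number field $k$ with $[k:\Q]\ll\deg x$ over which $(A,\lambda)$ and the points of $A[4]$ are defined. Such a field exists because the moduli space with level $4$ structure is fine. All endomorphisms of $A$ are then defined over $k$ \cite{Sil}. We may also assume that $k$ contains the splitting field $\widetilde Z$ of $Z$.

\begin{proof}[Proof of Proposition \ref{prop:degree}(i)]
An element of $\Gal(\overline\Q/k)$ acts on $\Lambda\otimes\Z_p$ and commutes with $\End_Z(V)$. So it acts by some $u\in(Z\otimes\Q_p)^\times$, and the Weil pairing gives $u\bar u\in\Z_p^\times$. Put $a=(u+\bar u)/2$ and $b=(u-\bar u)/2$. Both preserve $\Lambda\otimes\Z_p$; for $p=2$ this holds because $u$ and $\bar u$ act trivially on $\Lambda/4\Lambda$. Hence $b$ and $ab$ lie in $\fr\otimes\Z_p$, and
\begin{equation}\label{eq:square}
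u^2=u\bar u+2b^2+2ab\in(R\otimes\Z_p)^\times .
\end{equation}

Choose $\varpi\in\Lambda$ whose annihilator in $Z$ is the kernel of $Z\to Z_t$. Then $Z\varpi$ is the rational homology of an abelian subvariety $A'\subset A$, which is defined over $k$. Let $B\to A'$ be the isogeny for which $B$ has period lattice $R\varpi\cong R_t$. The variety $B$ has a model over the fixed field $k'$ of the stabilizer of $R\varpi\otimes\widehat\Z$ in $\Gal(\overline\Q/k)$. By \eqref{eq:square}, $\Gal(k'/k)$ embeds in the $2$-torsion of
\[
\prod_{p\mid\Delta_t}(\cO_{Z_t}\otimes\Z_p)^\times/(R_t\otimes\Z_p)^\times .
\]
Each factor has a bounded number of generators. Thus $[k':\Q]\ll\Delta_t^\epsilon\deg x$.

The simple factors of $B$ are pairwise non-isogenous. So the abelian subvarieties of $B$ correspond to the ideals of $Z_t$, and $\varpi$ is tangent to no proper one. Also, $B$ is isogenous to a product of varieties with maximal endomorphism rings, by an isogeny of degree $[\cO_{Z_t}:R_t]\le\Delta_t$. An isogeny changes $h_{\rm Fal}$ by at most half the logarithm of its degree. Hence \eqref{eq:colmez} gives $h_{\rm Fal}(B)\ll\Delta_t^\epsilon$.

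It remains to choose a polarization. Under the complex embeddings, $\fr_t$ is a lattice of covolume $O(\Delta_t^{1/2})$ whose nonzero vectors have length at least $1$. Its covering radius is therefore $O(\Delta_t^{1/2})$. So for some $T\ll\Delta_t^{1/2}$ there is $\xi\in\fr_t$ all of whose conjugates have absolute value in $[T,2T]$, with the signs that make $\Tr(\xi z\bar z')$ a Riemann form on $R_t$. The resulting polarization $\mathcal L$ is defined over an extension of $k'$ of bounded degree. It satisfies
\[
\deg_{\mathcal L}B=e_t!\,|N_{Z_t/\Q}\xi|^{1/2}\Delta_t^{1/2}\ge T^{e_t}\Delta_t^{1/2},
\qquad \|\varpi\|^2_{\mathcal L}\ll T .
\]
Now \eqref{eq:period} gives $\Delta_t^{1/(2e_t)}\ll\Delta_t^{\epsilon}(\deg x)^{1+\epsilon}$, which proves (i).
\end{proof}

Part (ii) is a form of the reflex norm argument used for generic CM fields; compare \cite{Ts12,UY}.

\begin{proof}[Proof of Proposition \ref{prop:degree}(ii)]
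For a factor $K$ of $Z$, let $\Phi_K$ be its CM type. Let $\rho\colon\Cl_{\widetilde Z}\to\Cl_Z$ be the reflex norm, whose $K$-component is
\[
\fa\longmapsto\prod_{\phi\in\Phi_K}\phi^{-1}\bigl(N_{\widetilde Z/\phi K}\,\fa\bigr).
\]
By the Shimura--Taniyama formula \cite{Shi}, the reflex norm of $N_{k/\widetilde Z}\mathfrak P$ is generated by the Frobenius endomorphism for almost every prime $\mathfrak P$ of $k$. So $\rho$ kills $N_{k/\widetilde Z}\Cl_k$. By class field theory, the image of $\rho$ has order at most $[k:\widetilde Z]\ll\deg x$.

Let $p\mid Q$, and let $K$ be the factor of $Z$ ramified at $p$. A generator $\tau$ of inertia at $p$ acts on the homomorphisms $Z\to\widetilde Z$ as a transposition. It commutes with complex conjugation $c$, so it exchanges some $\phi\in\Phi_K$ with $\bar\phi$. Consequently $\rho(\fa)/\rho(\tau^{-1}\fa)$ is trivial outside $K$, and its $K$-component is $\mathfrak b^{1-c}$, where $\mathfrak b=\phi^{-1}(N_{\widetilde Z/\phi K}\fa)$. These classes $\mathfrak b$ form a subgroup of bounded index in $\Cl_K$. Therefore
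\[
\deg x\gg\prod_K|\Cl_K^{1-c}|,
\]
where $K$ runs over the factors ramified at some prime dividing $Q$.

Let $K^+$ be the real subfield of $K$. By the ambiguous class number formula, the kernel of $1-c$ on $\Cl_K$ has order $O(|\Cl_{K^+}|D_K^\epsilon)$. The Brauer--Siegel theorem then gives $|\Cl_K^{1-c}|\gg(D_K/D_{K^+})^{1/2-\epsilon}$. Since $Q$ divides $\prod_K D_K/D_{K^+}$, part (ii) follows.
\end{proof}

\section{A Mass Formula with Uniform Local Bounds}\label{sec:mass}

In this section we express sums over CM points through $p$-adic integrals, and we bound those integrals uniformly in $p$ and $Z$. Fix a shape $\bfm$.

\subsection{Varieties of Embeddings}

Let $G=\Sp_{2g}$ over $\Z$. Let $Z_0=(\Q\times\Q)^e$, with the involution that exchanges the two entries of each pair. Let $y_0\colon Z_0\to M_{2g}(\Q)$ be the diagonal embedding in which the first entry of the $i$th pair acts on $m_i$ of the first $g$ basis vectors, and the second entry acts on the dual vectors. The centralizer of $y_0$ is the Levi subgroup $M=\prod_i\GL_{m_i}$. The conjugates of $y_0$ form the smooth affine variety $Y=G/M$.

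Let $\omega_G$ and $\omega_M$ generate the invariant top forms on $G$ and $M$ over $\Z$, and put $\omega=\omega_G/\omega_M$. Let $W$ be the finite group of automorphisms of $Z_0$ that preserve the involution and the multiplicities. It acts freely on $Y$ and preserves $\omega$ up to sign.

Let $Z$ be a product of CM fields with multiplicities, of shape $\bfm$. Let $Y_Z$ be the variety of embeddings $y\colon Z\to M_{2g}$ that have these multiplicities and carry conjugation to the symplectic adjoint. It is the twist of $Y$ by a homomorphism $\Gal(\overline\Q/\Q)\to W$. In particular, $\omega$ gives a measure $|\omega|_p$ on $Y_Z(\Q_p)$. Let $Y_Z(\Q)^+$ be the set of rational points whose stabilizer in $G(\R)$ is compact.

A CM point with center $Z$ gives a $G(\Z)$-orbit in $Y_Z(\Q)^+$, by choosing a symplectic basis of $\Lambda$. The orbit determines the point, because $y(Z\otimes\R)$ contains only one complex structure that is positive for the symplectic form.

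Put $L(s,Z)=\zeta_Z(s)/\zeta_F(s)$, and let $L_p$ be its Euler factor at $p$, evaluated at $s=1$. Call $y\in Y_Z(\Q_p)$ \emph{integral} if $y(\cO_Z)\subset M_{2g}(\Z_p)$. For $p\nmid 2D_Z$, the integral points correspond to unimodular hermitian lattices and form one $G(\Z_p)$-orbit. The orders of the finite classical groups show that this orbit has volume
\begin{equation}\label{eq:goodvolume}
L_p\cdot(1+O(p^{-2})).
\end{equation}

The next lemma is Siegel's mass formula in the form given by Tamagawa and Weil \cite{We}.

\begin{lemma}\label{lem:mass}
For each $p$, let $f_p\ge0$ be a $G(\Z_p)$-invariant function on $Y_Z(\Q_p)$, equal to $1$ on the integral points for almost all $p$. Put $f=\prod_pf_p$, and let $s$ be the number of fields in $Z$. For $y\in Y_Z(\Q)^+$,
\begin{equation}\label{eq:mass}
\sum_{y'\in G(\Z)\backslash G(\Q)y}\frac{f(y')}{|\Stab_{G(\Z)}y'|}
=2^sC_\bfm\,L(1,Z)\prod_pL_p^{-1}\int_{G(\Q_p)y}f_p\,|\omega|_p ,
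\end{equation}
where
\[
C_\bfm=\prod_{j=1}^g\zeta(2j)\cdot\prod_{i=1}^e\prod_{j=1}^{m_i}\frac{(j-1)!}{(2\pi)^j}.
\]
Moreover,
\begin{equation}\label{eq:massbound}
\sum_{y\in G(\Z)\backslash Y_Z(\Q)^+}f(y)\ll D_Z^\epsilon\prod_pL_p^{-1}\int_{Y_Z(\Q_p)}f_p\,|\omega|_p .
\end{equation}
\end{lemma}

\begin{proof}
The stabilizer $H$ of $y$ is a product of $s$ restrictions of scalars of unitary groups. Its Tamagawa number is $2^s$. Over $\overline\Q$ it is conjugate to $M$, and the form $\omega_H$ obtained from $\omega_M$ is Galois invariant up to sign. By the product formula, $\omega_H$ defines the Tamagawa measure. For this form, $H(\R)=\prod_iU(m_i)$ has volume $\prod_i\prod_{j\le m_i}(2\pi)^j/(j-1)!$. For the measure $\prod_pL_p|\omega_H|_p$ we obtain
\[
\vol\bigl(H(\A_f)/H(\Q)\bigr)=2^sL(1,Z)/\vol H(\R).
\]

We integrate $f(\gamma y)$ over $\gamma\in G(\A_f)/H(\Q)$ in two ways. Strong approximation gives $G(\A_f)=G(\widehat\Z)G(\Q)$, so the integral is the left side of \eqref{eq:mass} times $\vol G(\widehat\Z)=\prod_j\zeta(2j)^{-1}$. Integrating first over $H(\A_f)/H(\Q)$ then gives \eqref{eq:mass}.

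The $G(\Q)$-orbits on $Y_Z(\Q)$ are isometry classes of skew-hermitian $Z$-modules. By Landherr's theorem, each is determined by its localizations. There are at most $2^e$ possibilities at the real place. Finite subgroups of $G(\Z)$ have bounded order, and $L(1,Z)\ll D_Z^\epsilon$. Summing \eqref{eq:mass} over the orbits gives \eqref{eq:massbound}.
\end{proof}

\subsection{The Local Integrals}

Let $\mathfrak z\subset Z_0$ be the space of skew elements, with coordinates $\phi_1,\dots,\phi_e$ given by the first entries of the pairs. For a finite extension $\cK/\Q_p$ and $y\in Y(\cK)$, put
\[
\fr(y)=\{z\in\mathfrak z\otimes\cK: y(z)\in M_{2g}(\cO_\cK)\}.
\]
Let $r$ be the valuation of the determinant of a basis of this lattice, in the coordinates $\phi_i$. Put
\[
a_i=v(\phi_i\fr(y)),\qquad
b_{ij}=v\bigl((\phi_i-\phi_j)\fr(y)\bigr)+v\bigl((\phi_i+\phi_j)\fr(y)\bigr)\quad(i\ne j).
\]
These numbers are nonnegative and do not change when $\cK$ is enlarged. Define
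\begin{equation}\label{eq:psi}
\psi(y)=r-\sum_ia_i+\sum_i\binom{m_i+1}{2}a_i+\sum_{i<j}m_im_jb_{ij},
\qquad \psi_\epsilon=\psi+\epsilon\sum_ia_i .
\end{equation}
Both functions are $W$-invariant on $Y(\overline\Q_p)$. They therefore define functions on every $Y_Z(\Q_p)$.

\begin{theorem}\label{thm:uniform}
For each $\epsilon>0$, uniformly in $p$ and $Z$,
\[
\int_{Y_Z(\Q_p)}p^{-\psi_\epsilon}\,|\omega|_p\ll 1 .
\]
\end{theorem}

We first treat the split form, with no uniformity. Let $|\cdot|_\cK$ be the normalized absolute value of $\cK$.

\begin{lemma}\label{lem:split}
For every finite extension $\cK/\Q_p$, we have $\int_{Y(\cK)}|p|_\cK^{\psi_\epsilon}|\omega|_\cK<\infty$.
\end{lemma}

\begin{proof}
Let $U$ be the unipotent radical of a parabolic subgroup with Levi factor $M$, and let $\mathfrak u$ be its Lie algebra. We have $Y(\cK)=G(\cK)/M(\cK)$. By the Iwasawa decomposition, the integral is a constant times $\int_{U(\cK)}|p|_\cK^{\psi_\epsilon(uy_0)}du$.

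Identify $z\in\mathfrak z\otimes\cK$ with $y_0(z)$. The determinant of $\operatorname{ad}z$ on $\mathfrak u$ is, up to sign,
\[
\Pi(z)=\prod_i(2\phi_iz)^{\binom{m_i+1}{2}}\prod_{i<j}\bigl((\phi_iz)^2-(\phi_jz)^2\bigr)^{m_im_j}.
\]
If $\Pi(z)\ne0$, then $u\mapsto uzu^{-1}-z$ is a bijection $U(\cK)\to\mathfrak u(\cK)$ with Jacobian $\pm\Pi(z)$. The matrix $uzu^{-1}$ is integral exactly when $z$ and $uzu^{-1}-z$ are integral. So the set of $u$ with $z\in\fr(uy_0)$ has measure $|\Pi(z)|_\cK^{-1}$ if $z\in\cO_\cK^e$, and is empty otherwise. Hence
\[
\int_{U(\cK)}\int_{\fr(uy_0)}|\Pi(z)|_\cK\prod_i|\phi_iz|_\cK^{\epsilon-1}\,dz\,du
=\int_{\cO_\cK^e}\prod_i|\phi_iz|_\cK^{\epsilon-1}\,dz<\infty .
\]
On at least half of any lattice, each of the linear forms $\phi_i$ and $\phi_i\pm\phi_j$ has absolute value within a constant factor of its maximum. The lattice $\fr(uy_0)$ has volume $|p|_\cK^r$. So the inner integral on the left is at least a positive constant times $|p|_\cK^{\psi_\epsilon(uy_0)}$.
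\end{proof}

The passage to all twists combines Denef's computation of $p$-adic integrals on a resolution \cite{De} with the behavior of discrepancies under finite covers; compare \cite[Proposition 5.20]{KM}.

\begin{lemma}\label{lem:twist}
Let $\theta=\sum_ks_kv(\mathbf f_k)$ be a finite sum, where $s_k\in\R$ and each $\mathbf f_k$ is a tuple of regular functions on $Y$ over $\Q$ with no common zero. Suppose that $\theta$ is $W$-invariant on $Y(\overline\Q_p)$ for all $p$, and that $\int_{Y(\cK)}|p|_\cK^\theta|\omega|_\cK$ is finite for all $p$ and all finite extensions $\cK/\Q_p$. Then $\int_{Y_Z(\Q_p)}p^{-\theta}|\omega|_p$ is bounded independently of $p$ and $Z$.
\end{lemma}

\begin{proof}
Let $X=Y/W$, which is smooth. The square of $\omega$ descends to $X$, so the measures $|\omega|$ do too.

We claim that $\theta$ can be written in the stated form with functions on $X$. Averaging over $W$ replaces $\mathbf f_k$ by the tensor product of its $W$-translates, whose entries are permuted by $W$. The least valuation of these entries is $\min_jv(\sigma_j)/j$, where the $\sigma_j$ are their elementary symmetric functions. The $\sigma_j$ are regular on $X$ and have no common zero. Taking suitable powers of them proves the claim.

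The map $Y_Z(\Q_p)\to X(\Q_p)$ is locally measure preserving and has fibers of size at most $|W|$. So it suffices to bound $\int_{X(\Q_p)}p^{-\theta}|\omega|_p$ independently of $p$.

By resolution of singularities, $X$ has a smooth projective compactification $\overline X$ whose boundary has strict normal crossings and on which each of our tuples generates an invertible fractional ideal. There are then real numbers $\lambda_i$, one for each boundary component, such that the integrand is locally comparable to
\begin{equation}\label{eq:monomial}
\prod_i|z_i|^{\lambda_i-1}\,|dz| .
\end{equation}
Here the $z_i$ are the local coordinates that define boundary components. After spreading out, we may assume for almost all $p$ that the integrand equals \eqref{eq:monomial} on each residue disc of $\overline X(\Z_p)$.

Fix a boundary component. The normalization of $\overline X$ in $Y$ is smooth at a general point of a divisor above this component. Choose such a point over some $\cK$. If $t$ is a local equation of the divisor and $l$ is its ramification index, then the integrand near the point is comparable to $|t|_\cK^{l\lambda_i-1}$ times a smooth measure. The convergence on $Y(\cK)$ forces $\lambda_i>0$.

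Thus the integral over $X(\Q_p)$ converges for every $p$. For almost all $p$, each of the $O(p^{\dim X})$ residue discs contributes $O(p^{-\dim X})$ if it lies off the boundary. There are $O(p^{\dim X-j})$ discs on exactly $j$ boundary components, and each contributes $O(p^{j-\dim X})$. The total is $O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
For a rational subspace $\mathfrak s\subset\mathfrak z$, let $\mathbf f_{\mathfrak s}(y)$ be the exterior product of the images under $y$ of a basis of $\mathfrak s\cap\Z^e$. This tuple has no zero on $Y$. The theory of elementary divisors gives $r=-v(\mathbf f_{\mathfrak z})$. For a primitive integral linear form $\alpha$ it also gives $v(\alpha\fr(y))=v(\mathbf f_{\ker\alpha})-v(\mathbf f_{\mathfrak z})$. So $\psi_\epsilon$ has the form required by Lemma \ref{lem:twist}, and Lemma \ref{lem:split} supplies the convergence.
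\end{proof}

\section{A Local Inequality}\label{sec:local}

In this section we compare $\psi$ with the discriminants of Section \ref{sec:degree}. Assume that $e\ge2$. Fix a real number $w$, with $w>3/4$ if $g\ge3$ and $w>1$ if $g=2$. Put
\[
g_t=\sum_{i\le e_t}(m_i-t),\qquad \kappa_t=g_t+\frac{e_t+1}{2},\qquad
\cH=Q^{w/2}\,\Delta_m^{w/(2e_m)}\prod_{t=1}^m\Delta_t^{\kappa_t/2}.
\]
With $g_0=g$ we have $g_{t-1}=g_t+e_t$, so $e_t\kappa_t=\binom{g_{t-1}+1}{2}-\binom{g_t+1}{2}$. Thus $\sum_te_t\kappa_t=n$, and Proposition \ref{prop:degree} gives
\begin{equation}\label{eq:Hbound}
\cH(x)\ll(\deg x)^{n+2w+\epsilon}.
\end{equation}

The definitions of $\fr$, $P$, and $R$ make sense over $\Z_p$. So $v(\Delta_t)$ and $v(\cH)$ are functions on $Y_Z(\Q_p)$, where $v(\cH)$ is defined by linearity in the exponents. Put $\gamma=v(\cH)-\psi$. Finally, let $e^*$ be the largest degree of a field in $F$, and let
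\[
\beta(j)=\max\{1,(j-1)/2\}.
\]

\begin{proposition}\label{prop:local}
There is $\eta>0$, depending only on $g$ and $w$, such that the following hold on $Y_Z(\Q_p)$.
\begin{enumerate}[(i)]
\item For all $p$, we have $\gamma\ge-O(1)$.
\item If $p>2g$, $p\nmid D_F$, and $v(\Delta_1)>0$, then $\gamma\ge1+\eta$.
\item If $p>2g$ and $p\mid D_F$, then $\gamma\ge(\beta(e^*)+\eta)\,v(D_F)$.
\end{enumerate}
\end{proposition}

For part (iii) we need a lemma on orders in tamely ramified algebras.

\begin{lemma}\label{lem:tame}
Let $P$ be an order of index $p^I$ in the maximal order of a tamely ramified \'etale $\Q_p$-algebra $F$. Let $\phi_1,\dots,\phi_e$ be the homomorphisms $F\to\overline\Q_p$, and put $c_{ij}=v((\phi_i-\phi_j)P)$. Then
\[
\sum_i\sum_{j\ne i}c_{ij}\le v(D_F)+eI .
\]
\end{lemma}

\begin{proof}
Extend scalars to the completed maximal unramified extension of $\Q_p$. Then $I$ is the length of $\cO_F/P$. Fix $i$, and write $F=F'\times F''$, where $F'$ is the field through which $\phi_i$ factors. It is cyclic of some degree $l$, generated by $\pi$ with $\pi^l=p$. The numbers $1-1/l$ sum over $i$ to $v(D_F)$. So it suffices to prove
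\begin{equation}\label{eq:star}
\sum_{j\ne i}c_{ij}\le1-1/l+I .
\end{equation}

Let $P'$ be the image of $P$ in $F'$, and let $P''=P\cap F''$. Their colengths $I'$ and $I''$ in the maximal orders satisfy $I'+I''=I$. If $\phi_j$ factors through $F''$, then $v(\phi_jP'')\ge c_{ij}$. Hence these $j$ contribute at most $I''$ to \eqref{eq:star}.

The remaining $j$ correspond to the nontrivial automorphisms of $F'$. For $k\ge1$, let $o_k$ be the order of the group of automorphisms $\sigma$ such that $(\sigma-1)P'\subset\pi^{k+1}\cO_{F'}$. These $j$ contribute
\[
1-\frac1l+\frac1l\sum_{k\ge1}(o_k-1).
\]
Call $k$ a \emph{gap} if $o_k\nmid k$. If $k$ is a gap, a generator of the corresponding group acts nontrivially on $\pi^k\cO_{F'}/\pi^{k+1}\cO_{F'}$. So $P'$ has no element of $\pi$-adic valuation $k$. There are therefore at most $I'$ gaps, and they contribute at most $(l-1)I'$ to $\sum_k(o_k-1)$.

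If $k$ is not a gap, then the $o_k-1$ integers immediately before $k$ are gaps, since $o_k\mid o_{k'}$ for $k'<k$. These runs of gaps are disjoint for different $k$. So the non-gaps contribute at most $I'$. Thus $\sum_k(o_k-1)\le lI'$, which proves \eqref{eq:star}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Identify $Z\otimes\overline\Q_p$ with $Z_0\otimes\overline\Q_p$. The coordinates $\phi_i$ then extend to algebra homomorphisms, and their restrictions to $F$ are all the homomorphisms $F\to\overline\Q_p$. The lattice $\fr(y)$ is obtained from $\fr$ by extension of scalars.

Let $r_t$ and $q_t$ be the valuations of the determinants of bases of $\fr_t$ and $P_t$, in the coordinates $\phi_1,\dots,\phi_{e_t}$. Thus $r_1=r$. For $i\le e_t$ put
\[
S_{i,t}=\sum_{j\le e_t,\ j\ne i}b_{ij}.
\]
Suppose first that $p$ is odd. Then $v(\Delta_t)=2(r_t+q_t)$. The order $P$ is spanned by $1$ and the squares of elements of $\fr$, so
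\begin{equation}\label{eq:cb}
v\bigl((\phi_i-\phi_j)P\bigr)\ge b_{ij}.
\end{equation}
We have
\begin{equation}\label{eq:three}
\sum_{i\le e_t}a_i\le r_t,\qquad 2a_i+S_{i,t}\le2r_t,\qquad S_{i,t}\le q_t .
\end{equation}
The first inequality is immediate. For the second, compute $r_t$ in the coordinates $\phi_i$ and $\phi_j-\phi_i$ for $j\ne i$, then in the coordinates $\phi_i$ and $\phi_j+\phi_i$, and add the two bounds. For the third, compute $q_t$ in the first of these coordinate systems and use \eqref{eq:cb}.

The identities $\binom{m_i+1}{2}=\sum_{t\le m_i}(m_i-t+1)$ and $m_im_j=\sum_{t\le\min(m_i,m_j)}(m_i+m_j-2t+1)$, together with the first inequality in \eqref{eq:three}, give
\[
\psi\le\sum_{t=1}^m\Bigl(r_t+\frac12\sum_{i\le e_t}S_{i,t}+\sum_{i\le e_t}(m_i-t)(a_i+S_{i,t})\Bigr).
\]
Hence $\sum_t\kappa_t(r_t+q_t)-\psi\ge\sum_t\gamma_t$, where
\begin{equation}\label{eq:gammat}
\begin{aligned}
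\gamma_t={}&\frac{e_t-1}{2}\,r_t+\frac12\Bigl((e_t+1)q_t-\sum_{i\le e_t}S_{i,t}\Bigr)\\
&+\sum_{i\le e_t}(m_i-t)(r_t+q_t-a_i-S_{i,t}).
\end{aligned}
\end{equation}
By \eqref{eq:three}, the second term is at least $q_t/2$, and
\begin{equation}\label{eq:third}
r_t+q_t-a_i-S_{i,t}\ge\max\{q_t/2,\ r_t-a_i\}.
\end{equation}
So every $\gamma_t$ is nonnegative, and
\begin{equation}\label{eq:gamma}
\gamma\ge\gamma_1+\frac{w}{e_m}(r_m+q_m)+\frac w2\,v(Q).
\end{equation}
When $p=2$, both \eqref{eq:cb} and the formula for $v(\Delta_t)$ hold up to $O(1)$, and hence so do the later inequalities. This proves (i).

For (ii), suppose that $F$ is unramified at $p$. Then each $a_i$ lies in $\frac12\Z$, and $v(D_Z)$ is the number of $i$ with $a_i\notin\Z$. There are three cases.

\emph{No $a_i$ is positive.} Then $Z$ is unramified and $r_1$ is an integer. If $r_1=0$, then $\fr$ contains every integral skew element, so $R$ is maximal and $v(\Delta_1)=0$. Thus $r_1\ge1$, and \eqref{eq:third} gives $\gamma_1\ge(e-1)/2+g-e$. If $m\ge2$, this is at least $g/2\ge3/2$. If $m=1$, then \eqref{eq:gamma} gives $\gamma\ge(g-1)/2+w/g>1$.

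\emph{At least two $a_i$ are positive.} Then some $b_{ij}\ge1$, so $r_1\ge1$ and $q_1\ge1$ by \eqref{eq:three}. Hence
\[
\gamma_1\ge\frac{e-1}{2}+\frac12+\frac{g-e}{2}=\frac g2 .
\]
This suffices for $g\ge3$. For $g=2$, \eqref{eq:gamma} gives $\gamma\ge1+w$.

\emph{Exactly one $a_j$ is positive.} Let $T=\sum_{i\ne j}(m_i-\frac12)$, increased by $w/e_m$ if $m_j=m$. By \eqref{eq:third} and \eqref{eq:gamma},
\[
\gamma\ge Ta_j+\frac w2\,v(Q).
\]
Either $a_j\ge1$, or $a_j=1/2$ and $p\mid Q$. So $\gamma\ge\min\{T,(T+w)/2\}$. If $g=2$, then $T=(1+w)/2$ and the minimum exceeds $1$. If $g\ge3$, it suffices to check that $T>5/4$. If $m_i\ge2$ for some $i\ne j$, then $T\ge3/2$. Otherwise, either $m_j\ge2$ and $T\ge1/2+w$, or $m=1$ and $T=(g-1)/2+w/g$. Each of these exceeds $5/4$. This proves (ii).

For (iii), put $\delta=v(D_F)/2$. The index of $P$ in $\cO_F\otimes\Z_p$ is $p^{q_1-\delta}$, so $q_1\ge\delta$. Also $r_1\ge\delta$, since the integral skew elements form a free $\cO_F\otimes\Z_p$-module with an integral generator. Lemma \ref{lem:tame} and \eqref{eq:cb} give $\sum_iS_{i,1}\le2\delta+e(q_1-\delta)$. Substituting in \eqref{eq:gammat}, we get
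\[
\gamma_1\ge\frac{e-1}{2}\,r_1+\frac{q_1}{2}+\Bigl(\frac e2-1\Bigr)\delta+\frac{g-e}{2}\,q_1
\ge\Bigl(\frac{g+e}{2}-1\Bigr)\delta .
\]
We must show that $\gamma\ge C\delta$ for a constant $C>\max\{2,e^*-1\}$. Note that $e^*\ge2$, since $F$ is ramified.

If the $m_i$ are not all equal, then $e\ge e^*+1\ge3$ and $g\ge e+1$, so we may take $C=e-1/2$. If they are all equal, then $Z_m=Z$, and \eqref{eq:gamma} allows
\[
C=\frac{g+e}{2}-1+\frac{2w}{e}>e-1 .
\]
Since $e\mid g$, either $g+e\ge6$, or $g=e=2$ and $C=1+w$. In both cases $C>2$.
\end{proof}

\section{Points not of Elliptic Type}\label{sec:rest}

In this section we prove Theorem \ref{thm:rest}. The only information about number fields that we need is the following bound.

\begin{lemma}\label{lem:fields}
For $2\le j\le g$, the sum of $|\Cl_F[2]|$ over number fields $F$ of degree $j$ with $D_F\le X$ is $O(X^{\beta(j)+\epsilon})$.
\end{lemma}

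\begin{proof}
For $j=2$ this follows from genus theory. For $j=3$, there are $O(X)$ fields by the Davenport--Heilbronn theorem, and $|\Cl_F[2]|$ has bounded average \cite{Bh05}. For $j\ge4$ we use $|\Cl_F|\ll D_F^{1/2+\epsilon}$. There are $O(X)$ fields when $j=4$ or $5$ \cite{Bh05,Bh10}. For $j\ge6$ there are $O(X^{(j+2)/4})$ fields \cite{Sch}, and $(j+2)/4+1/2\le(j-1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rest}]
Fix a shape with $e\ge2$, a number $w$ as in Section \ref{sec:local}, and $\epsilon>0$. We will show that
\begin{equation}\label{eq:converge}
\sum_x\cH(x)^{-1}\Delta_1(x)^{-\epsilon}<\infty,
\end{equation}
where $x$ runs over the CM points of this shape. By \eqref{eq:Hbound} and Proposition \ref{prop:degree}, the number of such points of degree at most $d$ is then $O(d^{\,n+2w+O(\epsilon)})$. The theorem follows on taking $w$ close to $3/4$, or close to $1$ if $g=2$.

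First fix $Z$. We apply \eqref{eq:massbound} with $f_p=p^{-v(\cH)-\epsilon v(\Delta_1)}$. Since $\sum_ia_i\le v(\Delta_1)$, we have $f_p\le p^{-\gamma}p^{-\psi_\epsilon}$. For $p\nmid2D_Z$, the points with $v(\Delta_1)=0$ are exactly the integral points, and $f_p=1$ on them. We may assume $\eta\le1$. Theorem \ref{thm:uniform}, Proposition \ref{prop:local}, and \eqref{eq:goodvolume} give
\[
L_p^{-1}\int_{Y_Z(\Q_p)}f_p\,|\omega|_p=
\begin{cases}
O(1)&\text{if }p\le2g,\\
1+O(p^{-1-\eta})&\text{if }p>2g,\ p\nmid D_Z,\\
O(p^{-1-\eta})&\text{if }p>2g,\ p\mid D_Z,\ p\nmid D_F,\\
O\bigl(p^{-(\beta(e^*)+\eta)v(D_F)}\bigr)&\text{if }p>2g,\ p\mid D_F.
\end{cases}
\]
Let $u$ be the product of the primes in the third case. Then $D_Z\ll(uD_F)^{O(1)}$. The factor $D_Z^\epsilon$ in \eqref{eq:massbound} may be taken with any small exponent, and the product of the implied constants over $p\mid uD_F$ is $(uD_F)^{o(1)}$. So the points with center $Z$ contribute
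\[
O\bigl(u^{-1-\eta/2}D_F^{-\beta(e^*)-\eta/2}\bigr)
\]
to \eqref{eq:converge}.

Now fix $F$ and $u$. The algebra $Z$ is quadratic over $F$ and unramified at the primes not dividing $(2g)!\,uD_F$. By Kummer theory, there are $O(|\Cl_F[2]|(uD_F)^{\eta/4})$ such algebras. Each carries boundedly many choices of multiplicities. Hence the sum in \eqref{eq:converge} is at most a constant times
\[
\sum_{u\ge1}u^{-1-\eta/4}\sum_F|\Cl_F[2]|\,D_F^{-\beta(e^*)-\eta/4}.
\]
The function $\beta$ is nondecreasing. So the sum over $F$ converges, by Lemma \ref{lem:fields} applied to each field in $F$.
\end{proof}

\section{Points of Elliptic Type}\label{sec:ell}

In this section we prove Theorem \ref{thm:ell}. Let $D<0$ be a discriminant, not necessarily fundamental. Let $\cO_D\subset K=\Q(\sqrt D)$ be the order of discriminant $D$, let $h(D)=|\Pic\cO_D|$, and let $\chi_D$ be the Kronecker symbol. We may assume $D<-4$, so that
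\[
h(D)=\pi^{-1}|D|^{1/2}L(1,\chi_D).
\]

Let $\cC(D)$ be the set of CM points for which the center of $\End A$ is $\cO_D$. We embed $K$ in $\C$ through its action on the tangent space. Then $\cC(D)$ is the set of isometry classes of pairs $(\Lambda,\langle\,,\rangle)$ of the following kind: $\langle\,,\rangle$ is a positive definite hermitian form on a $g$-dimensional $K$-vector space $V$, and $\Lambda\subset V$ is a lattice with multiplier ring $\cO_D$ that is self-dual for $\Tr_{K/\Q}(\langle\,,\rangle/\sqrt D)$.

\subsection{The Mass}

Let $\mu_p(D)$ be the volume of the set of $y\in Y_K(\Q_p)$ with $y^{-1}(M_{2g}(\Z_p))=\cO_D\otimes\Z_p$. This set is open, and the lattice $\cO_D^g$ shows that it is nonempty. Put
\[
\nu_p(D)=|D|_p^{n/2}\Bigl(1-\frac{\chi_D(p)}{p}\Bigr)\mu_p(D),\qquad \nu(D)=\prod_p\nu_p(D),
\]
and
\[
\cM(D)=2C_{(g)}\,|D|^{n/2}L(1,\chi_D)\,\nu(D).
\]
Here $C_{(g)}$ is the constant of Lemma \ref{lem:mass} for the shape $(g)$. The positive number $\nu_p(D)$ depends only on the class of $D$ modulo squares of $p$-adic units.

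\begin{lemma}\label{lem:ellmass}
We have $\nu_p(D)\ll|D|_p^{-\epsilon}$ for all $p$. For odd $p$, we have $\nu_p(D)=1+O(p^{-2})$ if $p\nmid D$, and $\nu_p(D)=1+O(p^{-1})$ if $p\,\|\,D$. Moreover,
\[
\sum_{x\in\cC(D)}\frac{2}{|\Aut x|}=(1+\vartheta_D)\cM(D),
\]
where $|\vartheta_D|\le1$, and $\vartheta_D\to0$ as $|D|\to\infty$ with bounded conductor.
\end{lemma}

\begin{proof}
On the set defining $\mu_p(D)$ we have $\psi_\epsilon=(n+\epsilon)a_1$ and $a_1\le v(D)/2$. So the first bound follows from Theorem \ref{thm:uniform}. The second is \eqref{eq:goodvolume}.

Write $\mu_p=\mu_p^++\mu_p^-$, according to whether or not the determinant of the hermitian form is a local norm. We have $\mu_p^-=0$ for $p\nmid2D$. Suppose that $p$ is odd and $p\,\|\,D$. The lattices in question are then the unimodular hermitian lattices over $\Z_p[\sqrt D]$. There are two of them, one of each sign. The unitary group of each is smooth over $\Z_p$, and its special fiber is an extension of an orthogonal group $O_g$ by a vector group of dimension $n$.

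On $Y$, the form $\omega$ is a unit of $\Z[1/2]$ times the Pfaffian of the symplectic form $(a,b)\mapsto\Tr(J[a,b])$, where $J=y(1,-1)$. On $Y_K$ put $X=y(\sqrt D)=\sqrt D\,J$. Since $\dim Y=2n$, the measure $|\omega|_p$ is $p^{n/2}$ times the measure attached to $\Tr(X[a,b])$. Modulo $p$, the matrix $X$ is nilpotent with $g$ Jordan blocks of size $2$, so $\operatorname{ad}X$ still has rank $2n$. Hence $\Tr(X[a,b])$ is unimodular on the tangent lattice of the $G(\Z_p)$-orbit. It follows that
\[
\mu_p^\pm=p^{n/2}\cdot p^{-2n}\frac{|\Sp_{2g}(\F_p)|}{p^n|O_g(\F_p)|}=p^{n/2}\Bigl(\frac12+O(p^{-1})\Bigr),
\]
with the orthogonal group appropriate to each sign. This gives the third estimate.

Positive definite hermitian spaces correspond bijectively to choices of local signs with product $1$. Summing \eqref{eq:mass} over them gives the stated formula, with
\[
\vartheta_D=\prod_p\frac{\mu_p^+-\mu_p^-}{\mu_p^++\mu_p^-}.
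\]
Every factor has absolute value at most $1$, and the factor at an odd prime $p\,\|\,D$ is $O(1/p)$. The largest such prime tends to infinity when $|D|\to\infty$ with bounded conductor.
\end{proof}

\subsection{The Degree of a Typical Point}

By the main theorem of complex multiplication \cite{Shi}, $\Gal(\overline\Q/\Q)$ acts on $\cC(D)$ through $\Pic(\cO_D)\rtimes\Z/2$, the Galois group over $\Q$ of the ring class field. Up to the normalization of the Artin map, an invertible ideal $\fa$ acts by
\[
(\Lambda,\langle\,,\rangle)\longmapsto(\fa\Lambda,\ N(\fa)^{-1}\langle\,,\rangle).
\]
Complex conjugation acts by conjugating the $K$-structure and the form.

Let $\Sym(x)$ be the group, modulo $K^\times$, of the linear or antilinear similitudes $u$ of $V$ such that $u\Lambda=\fa\Lambda$ for some invertible fractional ideal $\fa$. It acts faithfully by conjugation on the lattice $\End_{\cO_D}(\Lambda)$ and preserves the positive definite form $\Tr(aa^*)$. So it is a finite subgroup of $\GL_{2g^2}(\Z)$, and its order is bounded. Each element of the stabilizer of $x$ in $\Pic(\cO_D)\rtimes\Z/2$ comes from such a $u$, and $u$ determines that element. Therefore
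\begin{equation}\label{eq:elldegree}
2h(D)/|\Sym(x)|\le\deg x\le2h(D).
\end{equation}
Call $x$ \emph{generic} if $\Sym(x)$ is trivial. A generic point has degree $2h(D)$ and has all the properties in Corollary \ref{cor:typical}.

We use the following case of \cite[Theorem 1.1 and \S3]{GL}. Let $g\ge3$, let $\ell$ be a prime, and let $\Gamma_1,\Gamma_2,\dots$ be pairwise non-conjugate lattices in $\mathcal G=\PGL_g(\Q_\ell)$. Choose $\Gamma_j\alpha\in\Gamma_j\backslash\mathcal G$ according to the invariant probability measure. Then for every compact set $\Omega\subset\mathcal G$,
\begin{equation}\label{eq:GL}
\operatorname{Prob}\bigl(\alpha^{-1}\Gamma_j\alpha\cap\Omega\not\subset\{1\}\bigr)\longrightarrow0 .
\end{equation}

\begin{lemma}\label{lem:generic}
Let $g\ge3$ and fix a prime $\ell$. As $|D|\to\infty$ with bounded conductor and $\chi_D(\ell)=1$, the number of non-generic points in $\cC(D)$ is $o(\cM(D))$.
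\end{lemma}

\begin{proof}
Give each point the weight $1/|\Aut x|$. Divide $\cC(D)$ into classes according to the isometry class of $\Lambda[1/\ell]$. It suffices to show that the weighted proportion of non-generic points tends to $0$ along any sequence of classes with $|D|\to\infty$. Since the conductor is bounded, we may pass to a subsequence in which the fields $K$ are distinct.

Fix $\Lambda$ in one of these classes. Since $\ell$ splits in $K$, the unitary group of $V\otimes\Q_\ell$ is $\GL_g(\Q_\ell)$. The isometry group $\Gamma_0$ of $\Lambda[1/\ell]$ is a cocompact lattice in it. The class is
\[
\Gamma_0\backslash\GL_g(\Q_\ell)/\GL_g(\Z_\ell),
\]
and the weights are proportional to Haar measure.

The linear and antilinear similitudes of $V\otimes\Q_\ell$, modulo scalars, form the group $\mathcal G^+=\mathcal G\rtimes\Z/2$, where the generator of $\Z/2$ acts by inverse transpose. Define $\Gamma^+\subset\mathcal G^+$ in the same way as $\Sym(x)$, with $\Lambda[1/\ell]$ in place of $\Lambda$. It is discrete, because it preserves a positive definite form on $\End_{\cO_D}(\Lambda)[1/\ell]$. It contains the image of $\Gamma_0$, so $\Gamma=\Gamma^+\cap\mathcal G$ is a lattice in $\mathcal G$.

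By Borel density, $\Gamma$ is a Zariski dense group of rational points of the projective unitary group of $V$. So its conjugacy class determines that group over $\Q$. For $g\ge3$ this group is an outer form of $\PGL_g$, and it determines $K$. Thus the lattices in our sequence are pairwise non-conjugate, and \eqref{eq:GL} applies.

Let $o$ be the vertex of the building of $\mathcal G$ given by $\Lambda\otimes\Z_\ell$. If the point represented by $\alpha\in\GL_g(\Q_\ell)$ is not generic, then a nontrivial element of $\alpha^{-1}\Gamma^+\alpha$ fixes $o$. By \eqref{eq:GL}, the probability that there is such an element in $\mathcal G$ tends to $0$.

To treat the other elements, put $o_i=\operatorname{diag}(\ell^i,1,\dots,1)\,o$. Let $\mathcal E_i$ be the event that some element of $\alpha^{-1}\Gamma^+\alpha$ outside $\mathcal G$ fixes $o_i$. By invariance of the measure, these events have the same probability. The relative position of $o_i$ and $o_j$ is $(j-i,0,\dots,0)$, taken up to permutation and a common shift. Elements outside $\mathcal G$ negate relative positions. Since $g\ge3$, no such element fixes both $o_i$ and $o_j$ when $i\ne j$.

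Suppose that $\mathcal E_i$ and $\mathcal E_j$ both occur, with $i\neq j$. The quotient of the two elements is then a nontrivial element of $\alpha^{-1}\Gamma\alpha$ in a compact set depending only on $i$ and $j$. By \eqref{eq:GL}, $\operatorname{Prob}(\mathcal E_i\cap\mathcal E_j)\to0$. Hence $\limsup\operatorname{Prob}(\mathcal E_0)\le1/N$ for every $N$, which completes the proof.
\end{proof}

\subsection{Summing over Discriminants}

Let $\mathbb E_p$ denote the average for Haar measure over the $p$-adic discriminants. These are the $D\in\Z_p$, with $D\equiv0,1\pmod4$ if $p=2$. Choose one such $D_p$ at random for each $p$, independently.

\begin{lemma}\label{lem:distribution}
For each real $s$, the mean of $\nu(D)^2L(1,\chi_D)^s$ over negative discriminants with $|D|\le X$ is bounded independently of $X$. As $X\to\infty$, the pair $(\nu(D),L(1,\chi_D))$ converges in distribution to
\[
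(\boldsymbol\nu,\mathbf L)=\Bigl(\prod_p\nu_p(D_p),\ \prod_p\Bigl(1-\frac{\chi_{D_p}(p)}{p}\Bigr)^{-1}\Bigr).
\]
\end{lemma}

\begin{proof}
Every fixed real power of $L(1,\chi_D)$ has bounded mean over fundamental discriminants. This follows from the moment asymptotics of \cite{GS}, with Siegel's theorem for the $O(\log X)$ exceptional discriminants omitted there. Passing from $D$ to $Df^2$ changes such a power by a factor $O(f^{1/2})$, so the same holds over all discriminants. By Lemma \ref{lem:ellmass},
\[
\nu(D)^4\ll\prod_{p\|D}\bigl(1+O(p^{-1})\bigr)\prod_{p^j\|D,\ j\ge2}O(p^{j/4}).
\]
This multiplicative function has bounded mean. The first claim follows by Cauchy--Schwarz.

For fixed $z$, the Euler factors at the primes $p\le z$ have the stated joint distribution, by the Chinese remainder theorem. It remains to show that the two products are close in probability to their truncations at $z$ when $z$ is large. For $\nu$ this follows from Lemma \ref{lem:ellmass}. Indeed, the discriminants divisible by $p^2$ for some $p>z$ have upper density $O(1/z)$, and $\sum_{p\mid D,\,p>z}1/p$ has mean $O(1/z)$.

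For $L(1,\chi_D)$ we recall the classical argument. By the P\'olya--Vinogradov inequality, it differs from its truncated Euler product by $\sum_k\chi_D(k)/k+o(1)$, where $k\le X^{2/3}$ has a prime factor greater than $z$. Square this sum and average over $|D|\le X$. The pairs $k,k'$ with $kk'$ a square contribute $O(z^{-1/2})$. By P\'olya--Vinogradov again, the other pairs contribute $O(X^{-1/3}\log X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ell}]
Let $N(D,d)$ be the number of points of $\cC(D)$ of degree at most $d$. By Lemma \ref{lem:ellmass} and \eqref{eq:elldegree}, we have $N(D,d)\ll\cM(D)$, and $N(D,d)=0$ unless $h(D)\le Cd$, where $C$ depends only on $g$. Lemma \ref{lem:distribution} gives
\[
\sum_{\substack{X<|D|\le2X\\ h(D)\le Cd}}\cM(D)
\le\sum_{X<|D|\le2X}\cM(D)\Bigl(\frac{Cd}{h(D)}\Bigr)^{n+4}\ll\frac{d^{\,n+4}}{X}.
\]
So for $T\ge1$, the discriminants with $|D|>Td^2$ contribute $O(d^{\,n+2}/T)$ to $N_g^{\rm ell}(d)$. The same lemma gives $\sum_{|D|\le d^2}\cM(D)\ll d^{\,n+2}$. Thus $N_g^{\rm ell}(d)\ll d^{\,n+2}$ for all $g\ge2$.

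Now let $g\ge3$ and fix $T$. The discriminants that have conductor at most $B$ and a split prime at most $B$ have density tending to $1$ as $B\to\infty$. So Lemmas \ref{lem:ellmass} and \ref{lem:generic} give
\[
N(D,d)=\cM(D)\bigl(\mathbf 1_{2h(D)\le d}+O(\varepsilon_D)\bigr),
\]
where $\varepsilon_D$ is bounded, is independent of $d$, and has mean square tending to $0$. The same formula holds if we count only generic points. By Cauchy--Schwarz and Lemma \ref{lem:distribution}, the error terms with $|D|\le Td^2$ sum to $o(d^{\,n+2})$.

Discriminants have density $1/2$ among the negative integers. Applying Lemma \ref{lem:distribution} on intervals shows that $|D|/d^2$ is asymptotically independent of $(\nu(D),L(1,\chi_D))$. The moment bounds give uniform integrability. Hence
\begin{equation}\label{eq:limit}
\lim_{d\to\infty}d^{-n-2}\sum_{\substack{|D|\le Td^2\\ 2h(D)\le d}}\cM(D)
=C_{(g)}\,\mathbb E\Bigl[\boldsymbol\nu\,\mathbf L\int_0^{\min\{T,\,(\pi/(2\mathbf L))^2\}}t^{n/2}\,dt\Bigr].
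\end{equation}
As $T\to\infty$, the right side tends to $\frac{2}{n+2}(\pi/2)^{n+2}C_{(g)}\,\mathbb E[\boldsymbol\nu\mathbf L^{-n-1}]$.

By Lemma \ref{lem:ellmass}, the local factor of $\boldsymbol\nu\mathbf L^{-n-1}$ at $p$ is positive, and both it and its square have mean $1+O(p^{-3/2})$. So the expectation is the convergent product of the local means. We conclude that $N_g^{\rm ell}(d)\sim c_g\,d^{\,n+2}$, where
\begin{equation}\label{eq:constant}
c_g=\frac{2}{n+2}\Bigl(\frac\pi2\Bigr)^{n+2}\prod_{j=1}^g\frac{\zeta(2j)\,(j-1)!}{(2\pi)^j}
\prod_p\mathbb E_p\Bigl[\nu_p(D)\Bigl(1-\frac{\chi_D(p)}{p}\Bigr)^{n+1}\Bigr]>0 .
\end{equation}
The generic points alone satisfy the same asymptotic, which proves the assertion about Corollary \ref{cor:typical}.

Finally, let $g=2$. If $2h(D)\le d$, then $N(D,d)\ge(1+\vartheta_D)\cM(D)$, by Lemma \ref{lem:ellmass} and \eqref{eq:elldegree}. The terms $\vartheta_D\cM(D)$ are negligible as above, and \eqref{eq:limit} also holds for $g=2$. This gives $N_2^{\rm ell}(d)\gg d^5$.
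\end{proof}

\end{document}
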